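\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\sd}{\mathsf{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sep}{sep}

\title[Scattering of abelian vortices]{Asymptotic completeness for the scattering of abelian vortices}
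\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of all geodesics in the moduli space of $N$ abelian Higgs vortices on the plane. Every geodesic splits, at an exponential rate, into rigid clusters moving with distinct constant velocities, and every such free motion is the limit of exactly one geodesic. In particular, vortices have no bound orbits. The proof rests on the plurisubharmonic variation of vortices, from which we deduce that the integral of a convex function against the magnetic field is convex along geodesics. The method also shows that the moduli spaces over the plane, a flat torus and a round sphere have nonnegative curvature operator.
\end{abstract}

\maketitle

\section{Introduction}

In 1980, Taubes \cite{Tau80,JT80} showed that an $N$-vortex solution of the critically coupled abelian Higgs model on the plane is determined by the $N$ zeros of its Higgs field, and that these zeros can be placed arbitrarily. The kinetic energy of the model induces a K\"ahler metric on the resulting moduli space $\M_N$. According to a principle of Manton \cite{Man82}, justified for vortices on finite time intervals by Stuart \cite{Stu94}, slowly moving vortices follow the geodesics of this metric. The scattering problem for $N$ vortices is to describe these geodesics for large time.

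The metric is not explicit for $N\ge2$. For two vortices, Ruback \cite{Rub88} found right-angle scattering, and Samols \cite{Sam92} computed the metric and the scattering angle numerically. Manton and Speight \cite{MS03} derived, by formal asymptotics, the metric for well separated vortices. For $N\geq 3$, only geodesics with a large symmetry group are understood in detail, as noted in \cite{BM03}; see \cite{Mac95} for these geodesics and \cite{ABW26} for recent work on collisions of several vortices. To our knowledge, it has remained open whether several vortices can orbit one another forever, and whether a general motion has any limiting form. In this paper we solve the scattering problem for every $N$.

\medskip
Let us describe the setting. We identify $\M_N$ with the space of monic polynomials $P(z)=\prod_{j=1}^N(z-z_j)$. The vortex with zeros $z_j$ is given by the unique solution of
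\begin{equation}\label{eq:taubes}
\Delta h=e^h-1+\pi\sum_{j=1}^N\delta_{z_j},\qquad \Delta=\partial_z\partial_{\bar z},
\end{equation}
which tends to $0$ at infinity. Here $e^h$ is the squared norm of the Higgs field, and $B=1-e^h$ is the \emph{magnetic field}. We denote by $g$ the $L^2$ metric on $\M_N$, recalled in Section~\ref{sect:background}. It is normalized so that $g=\pi|dz_1|^2$ for $N=1$. Geodesics are parametrized with constant, possibly zero, speed.

\begin{definition}
A \emph{scattering datum} is a set $\{(\nu_1,P_1),\dots,(\nu_r,P_r)\}$, where the $\nu_\alpha\in\C$ are distinct and the $P_\alpha$ are monic polynomials of degrees $N_\alpha\ge1$ with $\sum N_\alpha=N$. A curve $(P_t)$ in $\M_N$ \emph{has this datum} if, for large $t$,
\[
P_t(z)=\prod_{\alpha=1}^rP_{\alpha,t}(z-\nu_\alpha t),\qquad\text{with } P_{\alpha,t}\to P_\alpha\text{ in }\M_{N_\alpha}\text{ as }t\to+\infty .
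\]
\end{definition}

Thus $P_\alpha$ is the final shape of a rigid cluster which travels with velocity $\nu_\alpha$. Our main result says that geodesics and scattering data are in bijection.

\begin{theorem}\label{thm:main}
For every $N\geq1$, the geodesics of $(\M_N,g)$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every geodesic $(P_t)_{t\in\mathbb R}$ has a scattering datum. The coefficients of $P_{\alpha,t}-P_\alpha$ and of $\partial_tP_{\alpha,t}$ are $O(e^{-ct})$ for some $c>0$, and $|\dot P_t|_g^2=\pi\sum_\alpha N_\alpha|\nu_\alpha|^2$.
\item Every scattering datum is the datum of exactly one geodesic.
\item For Lebesgue almost every initial condition in $T\M_N$ one has $r=N$; that is, the configuration breaks up into single vortices.
\end{enumerate}
\end{theorem}

The rigid translations $P(z-\nu t)$ are geodesics, and by (ii) they are the only ones with $r=1$. Applying the theorem in both time directions, we obtain the absence of bound orbits.

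\begin{corollary}
Along every geodesic which is not a rigid translation, $\max_{j,k}|z_j-z_k|/|t|$ has positive limits as $t\to+\infty$ and as $t\to-\infty$.
\end{corollary}

\begin{remark}
These statements concern the geodesic flow. We make no claim about the hyperbolic field equations beyond the time intervals covered by \cite{Stu94}.
\end{remark}

The main ingredient of Theorem~\ref{thm:main} is a convexity property of the magnetic field. It holds for every configuration, including those in which the vortices overlap.

\begin{theorem}\label{thm:convex}
Let $\chi:\C\to\mathbb R$ be a smooth convex function whose derivatives of order at most two have polynomial growth. Then, along every geodesic of $\M_N$,
\[
\frac{d^2}{dt^2}\int_\C\chi B\ \geq\ 0 .
\]
The inequality is strict unless $\chi$ is affine or the geodesic is a rigid translation.
\end{theorem}

To prove this, we regard the solutions of \eqref{eq:taubes} as a family of canonical Hermitian metrics on the fibers of $\C\times\M_N\to\M_N$. We show that this family is plurisubharmonic in all variables, by the method of horizontal lifts which Schumacher \cite{Sch12} used for families of K\"ahler--Einstein metrics. The Hessian of $\int\chi B$ consists of the resulting positive term and of a term with no sign. We express the latter through the resolvent of a magnetic Schr\"odinger operator, and dominate it by means of Kato's inequality. Theorem~\ref{thm:convex} is analogous to Wolpert's convexity of length functions along Weil--Petersson geodesics \cite{Wol87}. The use of convex functions to obtain asymptotic velocities comes from $N$-body scattering theory; see \cite{DG97}.

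\medskip
The same computation determines the sign of the full Riemann tensor. Manton and Speight \cite[\S2]{MS03} observed that their asymptotic metric has nonnegative Ricci curvature, and asked whether the true metric has such positivity properties. We obtain the following answer, which also covers compact surfaces. We write $\M_N^0\subset\M_N$ for the \emph{centred} moduli space $\{\sum z_j=0\}$.

\begin{theorem}\label{thm:curvature}
Let $\Sigma$ be the Euclidean plane, or a flat torus or round sphere of area greater than $\pi N$. Then the moduli space of $N$ vortices on $\Sigma$ has nonnegative curvature operator. For the sphere, and for the centred space $\M^0_N$ of the plane with $N\geq2$, the curvature operator is positive definite on real $(1,1)$-vectors; in particular, all sectional curvatures are positive.
\end{theorem}

Nonnegativity of the curvature operator implies that of the sectional, bisectional and Ricci curvatures. Biswas and Schumacher \cite{BS09} expressed the curvature of vortex moduli spaces through Green operators. For line bundles this is formula \eqref{eq:gauss} below, whose two terms have opposite signs. B\"okstedt and Rom\~ao \cite{BR14} showed that the bisectional curvature cannot be nonnegative when $\Sigma$ is compact and $N\le-\chi(\Sigma)$, so some restriction on $\Sigma$ is necessary. Our formula for the curvature is modelled on those of Wolpert \cite{Wol86} and Berndtsson \cite{Ber11}. The use of the Green kernel to treat the curvature operator follows Wu's work \cite{Wu14} on the Weil--Petersson metric.

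\subsection*{Organization of the paper}
Section~\ref{sect:background} describes the $L^2$ metric and proves decay estimates which are uniform on $\M_N$. In Section~\ref{sect:variation} we establish the plurisubharmonic variation of vortices and Theorem~\ref{thm:convex}. Theorem~\ref{thm:main} is proved in Section~\ref{sect:scattering}, and Theorem~\ref{thm:curvature} in Section~\ref{sect:curvature}.

\section{Notation and background}\label{sect:background}

\subsection{General notation}
The surface $\Sigma$ is one of those in Theorem~\ref{thm:curvature}. Its metric is $\Omega|dz|^2$, and integrals are taken with respect to its area form. We set $\Delta=\Omega^{-1}\partial_z\partial_{\bar z}$ and $K=-\Delta\log\Omega$. Thus $K\geq0$ is a constant, equal to half the Gauss curvature. The letters $c,C$ stand for positive constants, not necessarily the same at each occurrence.

Let $T$ be the holomorphic tangent bundle of $\Sigma$, and let $E$ be a Hermitian holomorphic line bundle on $\Sigma$. Using the metrics, we identify $\overline E$ with $E^{-1}$ and $\Lambda^{0,1}$ with $T$, so that $s\bar s=|s|^2$ for a section $s$ of $E$. The two parts of the Chern connection become operators
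\[
\nabla:E\to E\otimes T^{-1},\qquad \nb:E\to E\otimes T .
\]
They obey the Leibniz rule, $\overline{\nabla s}=\nb\bar s$ and $\nabla^*=-\nb$. If a local holomorphic frame of $E$ has squared norm $e^{-\varphi}$, then
\begin{equation}\label{eq:comm}
\nabla\nb-\nb\nabla=\Delta\varphi .
\end{equation}
This commutator equals $K$ on $T$. On functions, $\nabla\nb=\nb\nabla=\Delta$.

We use the following form of Kato's inequality \cite{HSU77,HSU80}. If $V$ is smooth and bounded and $V\geq\mu$ for a constant $\mu>0$, then the operator below is invertible on $L^2(\Sigma,E)$, and the integral kernels satisfy
\begin{equation}\label{eq:kato}
\Bigl|\bigl(-\tfrac12(\nabla\nb+\nb\nabla)+V\bigr)^{-1}(x,y)\Bigr|\le(\mu-\Delta)^{-1}(x,y).
\end{equation}

\begin{lemma}\label{lem:coercive}
Let $0\le V\le1$ on $\C$, and suppose that $V\ge\frac12$ outside a set $Y$ of area at most $A_0$. Then $-\Delta+V:W^{2,2}\to L^2$ is invertible, and the norm of its inverse is bounded in terms of $A_0$.
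\end{lemma}

\begin{proof}
By the H\"older and Ladyzhenskaya inequalities,
$\int_Y|f|^2\le A_0^{1/2}\|f\|_4^2\le C\|f\|_2\|df\|_2$. Hence $\|f\|_2^2\le C\int(|df|^2+V|f|^2)$, and the lemma follows by elliptic regularity.
\end{proof}

\subsection{The moduli space and its metric}
Let $\M_N=\operatorname{Sym}^N\Sigma$. For each divisor $\sum z_j\in\M_N$, equation \eqref{eq:taubes} has a unique solution $h$. On the plane we require $h\to0$ at infinity, and then $h$ decays exponentially \cite{Tau80,JT80}. For compact $\Sigma$, see \cite{Bra90,GP94}. By the maximum principle $h<0$, so that $0<B\le1$.

Let $L\to\Sigma\times\M_N$ be the line bundle of the universal divisor, with its canonical section $\phi$. We give $L$ the metric for which $|\phi|^2=e^h$. In a local holomorphic frame, $\phi$ is a holomorphic function $P$ and $h=\log|P|^2-u$. Equation \eqref{eq:taubes} becomes
\begin{equation}\label{eq:vortex}
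\Delta u=B=1-|\phi|^2 .
\end{equation}
We set
\[
\cH=-\Delta+|\phi|^2,\qquad G=\cH^{-1},\qquad G_1=(1-\Delta)^{-1}.
\]
The operators $G$ and $G_1$ are positive and have positive kernels. The resolvent identity $G-G_1=GBG_1$ gives
\begin{equation}\label{eq:GG}
G(x,y)>G_1(x,y)\qquad(x\neq y).
\end{equation}

\begin{lemma}\label{lem:smooth}
The metric of $L$ is smooth on $\Sigma\times\M_N$. If $\Sigma=\C$ and $\theta\in C_c^\infty(\C)$ equals $1$ near the zeros of $P_0$, then $h-\theta\log|P|^2$ is a smooth function of $P$ near $P_0$ with values in $W^{k,2}$, for every $k$.
\end{lemma}

\begin{proof}
On $\C$, the function $f=h-\theta\log|P|^2$ solves $\Delta f=(1+F_1)e^f-1+F_2$, where $F_1,F_2$ are smooth in $(z,P)$ and supported in a fixed disc. It lies in every $W^{k,2}$, by exponential decay and elliptic regularity. The linearized operator is $-\cH$, which is an isomorphism $W^{k+2,2}\to W^{k,2}$. We conclude by the implicit function theorem and the uniqueness of $h$. For compact $\Sigma$, we argue in the same way with a smooth background metric on $L$.
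\end{proof}

Let $(s^i)$ be local holomorphic coordinates on $\M_N$. Subscripts $i,\bar j$ on $u$ denote derivatives. We write $D_i=\partial_i-u_i$ on sections of $L$, and $D_i=\partial_i$ on sections of $T$. Put
\[
\eta_i=D_i\phi,\qquad a_i=\nb u_i,\qquad \Psi_i=(\eta_i,a_i).
\]
Then $\Psi_i$ is a globally defined section of $L\oplus T$ over $\Sigma$. By Lemma~\ref{lem:smooth}, the section $\Psi_i$, the function $u_{i\bar j}$ and all their derivatives are square integrable, and depend smoothly on $s$ in $L^2$. The \emph{$L^2$ metric} is
\begin{equation}\label{eq:metric}
g_{i\bar j}=\langle\Psi_i,\Psi_j\rangle=\int_\Sigma(\eta_i\bar\eta_j+a_i\bar a_j).
\end{equation}

For a function $f$, a section $(\psi,b)$ of $L\oplus T$ and a section $\rho$ of $L\otimes T$, consider the operators and their adjoints
\begin{align*}
\sd_0f&=(-f\phi,\nb f),& \sd_1(\psi,b)&=\nb\psi+b\phi,\\
\sd_0^*(\psi,b)&=-\nabla b-\psi\bar\phi,& \sd_1^*\rho&=(-\nabla\rho,\rho\bar\phi).
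\end{align*}
We have $\sd_1\sd_0=0$ and $\sd_0^*\sd_0=\cH$. By \eqref{eq:comm} and \eqref{eq:vortex},
\begin{equation}\label{eq:P}
\cP:=\sd_1\sd_1^*=-\nb\nabla+|\phi|^2=1+K-\nabla\nb .
\end{equation}
This operator has the form in \eqref{eq:kato} with $V=1+\frac12(K-B)\geq\frac12$, so it is invertible.

We call a square integrable pair \emph{harmonic} if it is annihilated by $\sd_1$ and $\sd_0^*$. Harmonic pairs are the solutions of the linearized vortex equations which are orthogonal to the gauge orbit. Hence the next lemma shows that \eqref{eq:metric} is the usual metric \cite{Sam92}, up to constant rescalings of $\Sigma$ and of $g$.

\begin{lemma}\label{lem:basis}
The $\Psi_i$ form a basis of the space of harmonic pairs.
\end{lemma}

\begin{proof}
We have $D_k\nb=\nb D_k+a_k$ on sections of $L$. Differentiating $\nb\phi=0$ and \eqref{eq:vortex} therefore gives
\begin{equation}\label{eq:lin}
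\nb\eta_i=-a_i\phi,\qquad \nabla a_i=\partial_iB=-\eta_i\bar\phi ,
\end{equation}
so $\Psi_i$ is harmonic. Now let $(\psi,b)$ be harmonic. Near the zeros of $\phi$, solve $\nb f=b$. Then $\psi+f\phi$ is holomorphic, and its class modulo $\phi$ does not depend on $f$. For $\Psi_i$ we may take $f=u_i$, and we get the class of $\partial_iP$. These classes form a basis of the $N$-dimensional space of sections of $L$ over the divisor. If the class of $(\psi,b)$ vanishes, then $f=-\psi/\phi$ is smooth and square integrable, and $(\psi,b)=\sd_0f$. Thus $\cH f=0$, and $f=0$.
\end{proof}

\begin{lemma}\label{lem:second}
The metric $g$ is K\"ahler. If $\Gamma^n_{ik}$ are its Christoffel symbols, then
\[
\partial_{\bar j}\Psi_i=\sd_0u_{i\bar j},\qquad u_{i\bar j}=G(\eta_i\bar\eta_j),\qquad D_k\Psi_i=\Gamma^n_{ik}\Psi_n-\sd_1^*\rho_{ik},
\]
where $\rho_{ik}=\cP^{-1}(a_i\eta_k+a_k\eta_i)$.
\end{lemma}

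\begin{proof}
The first formula follows from the definitions. Applying $\partial_{\bar j}$ to $\nabla a_i=-\eta_i\bar\phi$ gives $\cH u_{i\bar j}=\eta_i\bar\eta_j$. Applying $D_k$ to \eqref{eq:lin} gives
\[
\sd_1D_k\Psi_i=-a_i\eta_k-a_k\eta_i,\qquad \sd_0^*D_k\Psi_i=0 .
\]
So $D_k\Psi_i+\sd_1^*\rho_{ik}$ is harmonic, and hence is a combination of the $\Psi_n$. Harmonic pairs are orthogonal to the images of $\sd_0$ and $\sd_1^*$. Therefore
\[
\partial_kg_{i\bar j}=\langle D_k\Psi_i,\Psi_j\rangle=\langle D_k\Psi_i+\sd_1^*\rho_{ik},\Psi_j\rangle .
\]
This is symmetric in $i,k$, and it identifies the coefficients of the combination with $\Gamma_{ik}^n$.
\end{proof}

For a tangent vector $X=X^i\partial_i$ we write
\[
(\eta,a)=\Psi_X=X^i\Psi_i,\qquad U=X^i\overline{X^j}u_{i\bar j},\qquad \rho=X^iX^k\rho_{ik}.
\]
Thus $|X|^2=\int(|\eta|^2+|a|^2)$, $U=G|\eta|^2\geq0$ and $\cP\rho=2a\eta$. The velocity of a curve $s(t)$ is identified with $X=\dot s^i\partial_i$.

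\subsection{Uniform decay on the plane}
In this subsection $\Sigma=\C$, and $\ell(z)=\min_j|z-z_j|$. Away from the zeros, the derivative $h_X=X^i\partial_ih$ satisfies
\begin{equation}\label{eq:hX}
\eta=h_X\phi,\qquad a=-\partial_{\bar z}h_X,\qquad \cH h_X=0 .
\end{equation}
In particular, $\Delta|h_X|\geq|\phi|^2|h_X|$ there, in the sense of distributions.

\begin{lemma}\label{lem:decay}
The following estimates hold with constants depending only on $N$.
\begin{enumerate}[label=(\roman*)]
\item $\|h\|_{L^1}\le C$, and $B\le|h|\le Ce^{-c\ell}$ on $\{\ell\ge1\}$.
\item If $|X|=1$, then $|h_X|+|\eta|+|a|+U\le Ce^{-\ell}$ on $\{\ell\geq C\}$, and $\|a\|_{L^1}\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_1$ be the solution with one zero at the origin, and put
\[
\underline h(z)=\sum_jh_1\bigl((z-z_j)/\sqrt N\bigr).
\]
Each summand is at least $\underline h$, so $\Delta\underline h\ge e^{\underline h}-1$ away from the zeros. The function $\underline h-h$ is smooth, tends to $0$ at infinity, and is subharmonic where it is positive. Hence $\underline h\le h<0$, which proves (i).

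Choose $R_0=R_0(N)$ so that $|\phi|^2\geq\frac12$ on $\{\ell\geq R_0\}$. On this set $|h_X|$ is subharmonic and has $L^2$ norm at most $\sqrt2$. So $|h_X|\le C$ on $\{\ell\geq R_0+1\}$. The function $b=\sum_je^{-|z-z_j|}$ satisfies $\Delta b\le b/4$, whereas $\Delta|h_X|\geq|h_X|/2$ and $h_X\to0$ at infinity. By the maximum principle, $|h_X|\le Cb$ on $\{\ell\geq R_0+1\}$. The pointwise bounds on $\eta$ and $a$ follow from \eqref{eq:hX} and interior estimates. Together with $\|a\|_2\le1$, they give $\|a\|_1\le C$.

By Lemma~\ref{lem:coercive}, the operator $G:L^2\to L^\infty$ is uniformly bounded. By duality, so is $G:L^1\to L^2$, and hence $\|U\|_2\le C$. On $\{\ell\geq R_0+1\}$ we have $\Delta U\geq U/2-Cb$. The mean value inequality gives $U\le C$ on $\{\ell\geq R_0+2\}$, and the same barrier then gives $U\le Cb$ on this set.
\end{proof}

If $\chi$ and its derivatives of order at most two have polynomial growth, then \eqref{eq:taubes} yields
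\begin{equation}\label{eq:moments}
\int\chi B=\pi\sum_j\chi(z_j)-\int h\,\Delta\chi .
\end{equation}
We shall use in particular the function $F=\int(1+|z|^2)^{1/2}B$ on $\M_N$. By \eqref{eq:moments}, \eqref{eq:lin} and Lemma~\ref{lem:decay},
\begin{equation}\label{eq:F}
\Bigl|F-\pi\sum_j|z_j|\Bigr|\le C,\qquad |dF|_g\le C .
\end{equation}
Thus $F$ is proper and Lipschitz, and so $g$ is complete.

Finally, we recall Samols' splitting of the centre of mass $Z=\frac1N\sum z_j$. Put $p=\nabla\phi$. The generator $\partial_Z$ of translations corresponds to the harmonic pair $-(p,B)$. By \eqref{eq:lin} and \eqref{eq:moments},
\[
\langle\Psi_X,\Psi_{\partial_Z}\rangle=-\int(\eta\bar p+aB)=-\int a=\int z\,\partial_za=\pi N\,dZ(X).
\]
Since translations are isometries, it follows that
\begin{equation}\label{eq:split}
(\M_N,g)=(\C,\pi N|dZ|^2)\times(\M_N^0,g).
\end{equation}
In particular, if $P_t(z)$ is a geodesic, then so is $P_t(z+\nu t)$ for every $\nu\in\C$.

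\section{Variation of vortices}\label{sect:variation}

\subsection{Plurisubharmonic variation}
We return to a general $\Sigma$ and fix a tangent vector $X$. With $p=\nabla\phi$, set
\[
v=\frac aB,\qquad\zeta=\eta-vp,\qquad\kappa=\nb v .
\]
The vector field $X-v$ is the horizontal lift of $X$ with respect to the curvature form of $L$. The section $\zeta$ is the derivative of $\phi$ along this lift, and $\kappa$ is its Kodaira--Spencer form up to sign.

On the plane $1/B$ grows exponentially. The next lemma justifies the integrations by parts below.

\begin{lemma}\label{lem:growth}
Let $\Sigma=\C$, and fix the vortex and $X$. Then $v$ and all its derivatives are bounded, while $B,p,\eta,\zeta$ and all their covariant derivatives are $O(B)$.
\end{lemma}

\begin{proof}
It suffices to work outside a large disc. There $-h$ is comparable to $B$, and it is a positive solution of $\Delta f=\frac{e^h-1}{h}f$. The coefficient of this equation is bounded with all its derivatives. By Harnack's inequality and interior estimates, $B$ varies by a bounded factor on unit discs, and all derivatives of $h$ are $O(B)$. Next, $\cH B=e^h|h_z|^2\geq0$ and $\cH|h_X|\le0$, so $|h_X|\le CB$ by the maximum principle. By interior estimates, all derivatives of $h_X$ are $O(B)$. The lemma follows from \eqref{eq:hX} and $p=h_z\phi$.
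\end{proof}

From \eqref{eq:comm} and \eqref{eq:vortex} we have
\begin{equation}\label{eq:basic}
\nabla B=-p\bar\phi,\qquad\nb p=-B\phi .
\end{equation}
We claim that
\begin{equation}\label{eq:first}
B\nabla v=-\zeta\bar\phi,\qquad\nb\zeta=-\kappa p,\qquad\nabla(B\kappa)=KBv-\frac{\zeta\bar p}B .
\end{equation}
The first two identities follow at once from \eqref{eq:lin} and \eqref{eq:basic}. For the third, write $B\kappa=\nb a+v\bar p\phi$ and add the two formulas
\[
\nabla\nb a=Ka+|\phi|^2a-\eta\bar p,\qquad
\nabla(v\bar p\phi)=-\frac{|\phi|^2\zeta\bar p}{B}-|\phi|^2a+v|p|^2,
\]
using $1+|\phi|^2/B=1/B$.

The following is the analogue for vortices of Schumacher's equation \cite{Sch12}.

\begin{proposition}\label{prop:psh}
Set
\[
\Lambda=U-B|v|^2,\qquad m=\frac{|\zeta|^2}B+B|\kappa|^2+KB|v|^2 .
\]
Then $\Lambda=Gm\geq0$. In particular, $|a|^2\le BU$, and $L$ has semipositive curvature on $\Sigma\times\M_N$.
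\end{proposition}

\begin{proof}
We have $\nabla(B|v|^2)=\nabla(a\bar v)=-\eta\bar\phi\bar v+v\,\overline{B\kappa}$. Applying $\nb$ and using \eqref{eq:lin} and \eqref{eq:first}, we get
\[
\Delta(B|v|^2)=|\phi|^2B|v|^2-\eta\,\overline{vp}+\frac{|\phi|^2\eta\bar\zeta}B+B|\kappa|^2+KB|v|^2-\frac{vp\bar\zeta}B .
\]
Since $vp=\eta-\zeta$, the second, third and last terms add up to $|\zeta|^2/B-|\eta|^2$. Hence $\cH(B|v|^2)=|\eta|^2-m$, and so $\cH\Lambda=m$. As $\Lambda\in W^{2,2}$, this gives $\Lambda=Gm$. The last assertion holds because $B>0$ and $\Omega B\Lambda$ is the determinant of the complex Hessian of $u$ with respect to $\partial_z$ and $X$.
\end{proof}

If $m\equiv0$, then $\zeta=0$ and $\kappa=0$, so $v$ is parallel by \eqref{eq:first} and $\Psi_X=(vp,vB)$. If moreover $K>0$, then $v=0$. Therefore
\begin{equation}\label{eq:kernel}
m\equiv0\quad\Longrightarrow\quad
\begin{cases}X\in\C\,\partial_Z&\text{if }\Sigma=\C,\\ X=0&\text{if }K>0.\end{cases}
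\end{equation}

\subsection{Convexity along geodesics}
We now express $\rho$ in terms of the horizontal lift. Define the following sections, each of which is quadratic in $X$:
\[
w=Bv^2,\qquad\sigma=v(\eta+\zeta)=2v\zeta+v^2p,\qquad\gamma=2\kappa\zeta+Kw\phi,\qquad\epsilon=w\phi+\nb\rho .
\]
On $L\otimes T^2$, consider the operator $\cQ=1+K-\nb\nabla$. By \eqref{eq:comm}, it has the form in \eqref{eq:kato} with $V=1+2K+B/2\geq1$. Hence
\begin{equation}\label{eq:Qkernel}
|\cQ^{-1}(x,y)|\le G_1(x,y).
\end{equation}

\begin{lemma}\label{lem:key}
We have
\begin{gather}
\nabla w=-\sigma\bar\phi,\qquad 2a\eta=\nabla(w\phi)+\sigma,\label{eq:key1}\\
\nabla\epsilon=(1+K)\rho-\sigma,\qquad\cQ\epsilon=\gamma .\label{eq:key2}
\end{gather}
Moreover, $|\epsilon|\le G_1m$.
\end{lemma}

\begin{proof}
By \eqref{eq:basic} and \eqref{eq:first}, $\nabla w=-(v^2p+2v\zeta)\bar\phi$. Consequently,
\[
\nabla(w\phi)+\sigma=B\sigma+Bv^2p=2Bv\eta=2a\eta .
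\]
Combining this with $\cP\rho=2a\eta$ and \eqref{eq:P}, we find
\[
\nabla\epsilon=(2a\eta-\sigma)+\bigl((1+K)\rho-2a\eta\bigr)=(1+K)\rho-\sigma .
\]
Again by \eqref{eq:basic} and \eqref{eq:first}, $\nb\sigma=2\kappa\zeta-w\phi$. Hence
$\cQ\epsilon=(1+K)w\phi+\nb\sigma=\gamma$.
Finally, $|\gamma|\le m$, because $2|\kappa\zeta|\le|\zeta|^2/B+B|\kappa|^2$ and $|\phi|\le1$. Since $\epsilon\in L^2$, the last assertion follows from \eqref{eq:Qkernel}.
\end{proof}

The next proposition gives the local conservation laws for flux, momentum and energy along a geodesic. The inequality $|S|\le U$ says that the stress tensor is positive semidefinite.

\begin{proposition}\label{prop:laws}
Let $\Sigma=\C$, let $X$ be the velocity of a geodesic, and set $S=w-\epsilon\bar\phi$. Then
\begin{gather}
\partial_tB=2\re\partial_za,\qquad\partial_ta=\partial_{\bar z}U+\partial_zS,\label{eq:laws}\\
\partial_t(|\eta|^2+|a|^2)=2\re\partial_z(\rho\bar\eta+Ua).\label{eq:energy}
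\end{gather}
Moreover, $U-|S|\geq(G-G_1)m\geq0$ and $\|\rho\|_{L^1}\le2|X|^2$.
\end{proposition}

\begin{proof}
The first equation follows from \eqref{eq:lin}. By Lemma~\ref{lem:second} and the geodesic equation, the covariant time derivative of $\Psi_X$ is $\sd_0U-\sd_1^*\rho$. That is,
\[
D_t\eta=\nabla\rho-U\phi,\qquad\partial_ta=\nb U-\rho\bar\phi .
\]
Since $K=0$ and $\nabla\bar\phi=0$, Lemma~\ref{lem:key} gives $\rho\bar\phi=(\sigma+\nabla\epsilon)\bar\phi=-\nabla S$. This proves \eqref{eq:laws}. Equation \eqref{eq:energy} follows from the identities
\[
\nabla(\rho\bar\eta)=\bar\eta\nabla\rho-\bar a\rho\bar\phi,\qquad\nb(U\bar a)=\bar a\nb U-\bar\eta U\phi ,
\]
which are consequences of \eqref{eq:lin}. By Proposition~\ref{prop:psh} and Lemma~\ref{lem:key},
\[
U-|S|\geq\Lambda-|\epsilon|\geq(G-G_1)m .
\]
Lastly, \eqref{eq:kato} gives $|\rho|\le(\frac12-\Delta)^{-1}|2a\eta|$, so $\|\rho\|_1\le2\|2a\eta\|_1\le2|X|^2$.
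\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
For real $\chi\in C_c^\infty(\C)$, equations \eqref{eq:laws} give
\begin{equation}\label{eq:virial}
\frac{d^2}{dt^2}\int\chi B=2\int\bigl(\chi_{z\bar z}U+\re(\chi_{zz}S)\bigr).
\end{equation}
By Lemma~\ref{lem:decay} and $|S|\le U$, the functions $B,a,U,S$ decay exponentially, locally uniformly in $t$. So \eqref{eq:virial} extends, by a cut-off argument, to the functions $\chi$ in the theorem. Convexity of $\chi$ means that $|\chi_{zz}|\le\chi_{z\bar z}$. The right-hand side of \eqref{eq:virial} is therefore at least
\[
2\int\chi_{z\bar z}\,(G-G_1)m\ \geq\ 0 .
\]
By \eqref{eq:GG}, this integral vanishes only if $\chi$ is affine or $m\equiv0$. In the second case the geodesic is a rigid translation, by \eqref{eq:kernel} and \eqref{eq:split}.
\end{proof}

\section{Asymptotic completeness of vortex scattering}\label{sect:scattering}

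In this section $\Sigma=\C$.

\subsection{Existence of scattering data}
We fix a geodesic $(P_t)$, with zeros $z_j(t)$. Constants may now depend on this geodesic.

\begin{lemma}\label{lem:velocity}
The divisor formed by the points $z_j(t)/t$ converges in $\operatorname{Sym}^N\C$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
Let $\nu\in\C$. Along the geodesic $P_t(z+\nu t)$, the function $F$ is convex by Theorem~\ref{thm:convex} and Lipschitz by \eqref{eq:F}. Hence $F/t$ has a finite limit. By \eqref{eq:F} again,
\[
\Theta(\nu)=\lim_{t\to+\infty}\sum_j\Bigl|\frac{z_j(t)}t-\nu\Bigr|
\]
exists and is finite. In particular, the divisors remain in a compact set. Each of their limit points $\{\omega_1,\dots,\omega_N\}$ satisfies $\sum_j|\omega_j-\nu|=\Theta(\nu)$ for all $\nu$. The singularities of $\Delta\Theta=\frac14\sum_j|\omega_j-\nu|^{-1}$ determine the $\omega_j$ and their multiplicities. So there is only one limit point.
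\end{proof}

Let $\nu_1,\dots,\nu_r$ be the distinct points of the limit divisor, with multiplicities $N_\alpha$. For large $t$, we group the zeros according to the point $\nu_\alpha$ which is nearest to $z_j(t)/t$. This gives a factorization $P_t(z)=\prod_\alpha P_{\alpha,t}(z-\nu_\alpha t)$, in which $P_{\alpha,t}\in\M_{N_\alpha}$ depends smoothly on $t$. So far we know only that the zeros of $P_{\alpha,t}$ are $o(t)$.

\begin{proposition}\label{prop:freeze}
The coefficients of $\partial_tP_{\alpha,t}$ are $O(e^{-ct})$.
\end{proposition}

\begin{proof}
Replacing $P_t(z)$ by the geodesic $P_t(z+\nu_\alpha t)$, we may assume that $\nu_\alpha=0$. Choose $\theta\in C_c^\infty(\C)$ with $0\le\theta\le1$, equal to $1$ near $0$ and vanishing near the other $\nu_\beta$. Put $\theta_t(z)=\theta(z/t)$. For large $t$, the derivatives of $\theta_t$ in $z$ and $t$ are supported in a set on which $|z|\le Ct$ and $\ell\geq ct$. By Lemma~\ref{lem:decay} and $|S|\le U$,
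\begin{equation}\label{eq:negl}
B,\ h_X,\ \eta,\ a,\ U,\ S\ =\ O(e^{-ct})\qquad\text{on this set.}
\end{equation}

\smallskip
\textbf{Step 1.} Consider the kinetic energy of the cluster,
\[
\cE(t)=\int\theta_t(|\eta|^2+|a|^2).
\]
By \eqref{eq:energy}, \eqref{eq:negl} and the bound on $\|\rho\|_1$, we have $\cE'(t)=O(e^{-ct})$. Hence $\cE(t)=\cE_\infty+O(e^{-ct})$ for some $\cE_\infty\geq0$.

\smallskip
\textbf{Step 2.} We claim that $\cE_\infty=0$. Let $I(t)=\int\theta_t|z|^2B$. The function $\Delta(\theta_t|z|^2)$ is uniformly bounded, and the zeros in the support of $\theta_t$ are $o(t)$. Thus \eqref{eq:moments} and Lemma~\ref{lem:decay} give $I(t)=o(t^2)$. On the other hand, \eqref{eq:laws} and \eqref{eq:negl} give
\[
I''(t)=2\int\theta_tU+O(e^{-ct}).
\]
Since $\cH U=|\eta|^2$, we have
\[
\int\theta_t|\phi|^2U=\int\theta_t|\eta|^2+O(e^{-ct}).
\]
By Proposition~\ref{prop:psh}, we also have $\int\theta_tBU\geq\int\theta_t|a|^2$. As $|\phi|^2+B=1$, we conclude that $I''(t)\geq2\cE_\infty-Ce^{-ct}$. This is compatible with $I(t)=o(t^2)$ only if $\cE_\infty=0$. Hence $\cE(t)=O(e^{-ct})$.

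\smallskip
\textbf{Step 3.} For $1\le k\le N_\alpha$, let $\tau_k(t)$ be the sum of the $k$-th powers of the zeros of $P_{\alpha,t}$. We apply \eqref{eq:moments} with $\chi=\theta_{t_1}z^k$ for $t$ near $t_1$, and differentiate at $t=t_1$. Writing $t$ for $t_1$, we obtain
\[
\pi\tau_k'(t)=\int\theta_tz^k(\partial_za+\partial_{\bar z}\bar a)+2\int(\re h_X)\,\Delta(\theta_tz^k)=-k\int\theta_tz^{k-1}a+O(e^{-ct}).
\]
The last integral is $O(t^k\cE(t)^{1/2})$, by the Cauchy--Schwarz inequality. So $\tau_k'$ decays exponentially and $\tau_k$ is bounded. The proposition follows from Newton's identities.
\end{proof}

\subsection{Widely separated clusters}
Fix $N_1,\dots,N_r$ with sum $N$, and let
\[
\iota:\M_{N_1}\times\dots\times\M_{N_r}\to\M_N
\]
be the multiplication of polynomials. It is a local biholomorphism where the factors are pairwise coprime. Let $g_\infty$ be the product of the $L^2$ metrics. On the product we use the global coordinates $x=(Z_\alpha,q_\alpha)_\alpha$, where $Z_\alpha$ is the centre of the $\alpha$-th factor and $q_\alpha\in\M^0_{N_\alpha}\cong\C^{N_\alpha-1}$ is that factor after centring. We put $\sep(x)=\min_{\alpha\ne\beta}|Z_\alpha-Z_\beta|$, with $\sep=+\infty$ if $r=1$.

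\begin{lemma}\label{lem:cluster}
If the $q_\alpha$ stay in a bounded set and $\sep(x)\to\infty$, then $\iota^*g-g_\infty$ and its derivatives of order at most two are $O(e^{-c\sep(x)})$.
\end{lemma}

\begin{proof}
Call a quantity \emph{small} if it is $O(e^{-c\sep(x)})$ for some $c>0$, whenever the $q_\alpha$ are bounded. Suppose that a Banach space valued function of $x$ is small and has bounded derivatives of every order. Then each of its derivatives is small, by the Landau--Kolmogorov interpolation inequalities on unit balls. We shall use this twice.

Let $h_\alpha,B_\alpha,\phi_\alpha,\eta_\alpha,a_\alpha$ be the fields of the $\alpha$-th factor on its own. By Lemma~\ref{lem:smooth} and translation invariance, $B_\alpha,\eta_\alpha,a_\alpha$ and all their $x$-derivatives are bounded in $W^{2,2}$, for bounded tangent vectors. By Lemma~\ref{lem:decay}, the three fields are $O(e^{-c|z-Z_\alpha|})$.

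The function $f=h-\sum_\alpha h_\alpha$ depends smoothly on $x$ in $W^{2,2}$. With $\Pi=\prod_\alpha(1-B_\alpha)$, it satisfies
\begin{equation}\label{eq:f}
\Delta f=\Pi e^f-1+\sum_\alpha B_\alpha .
\end{equation}
We rewrite this as
\[
(-\Delta+V)f=1-\Pi-\sum_\alpha B_\alpha,\qquad V=\int_0^1\exp\Bigl(\lambda h+(1-\lambda)\sum_\alpha h_\alpha\Bigr)d\lambda .
\]
Each term of $1-\Pi-\sum B_\alpha$ contains a product $B_\alpha B_\beta$ with $\alpha\neq\beta$, so this function is small in $L^2$. By Lemma~\ref{lem:decay}, the potential $V$ satisfies the hypothesis of Lemma~\ref{lem:coercive} with a fixed $A_0$. Hence $f$ is small in $W^{2,2}$.

Now apply to \eqref{eq:f} an $x$-derivative $\partial^\mu$ of positive order. This expresses $\cH\partial^\mu f$ as a sum of products. The factors of each product are among $e^f$, the $1-B_\alpha$, the derivatives of the $B_\alpha$, and the lower derivatives of $f$. At least one factor is a derivative. Since $W^{2,2}\subset L^2\cap L^\infty$, Lemma~\ref{lem:coercive} and induction show that every $\partial^\mu f$ is bounded in $W^{2,2}$. By interpolation, every $\partial^\mu f$ is small in $W^{2,2}$.

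The metric of $L$ is $e^f$ times the tensor product of the metrics of the factors. So, if $X$ is tangent to the $\alpha$-th factor,
\[
\eta=(\eta_\alpha+f_X\phi_\alpha)\prod_{\beta\ne\alpha}\phi_\beta,\qquad a=a_\alpha-\partial_{\bar z}f_X .
\]
Inserting this in \eqref{eq:metric}, we see that the coefficients of $\iota^*g$ have bounded derivatives of every order. They differ from those of $g_\infty$ by integrals of two kinds. Those of the first kind contain one of $e^f-1$, $f_X$, $\partial_{\bar z}f_X$ or their conjugates. Those of the second kind contain exponentially decaying fields of two different clusters. Both kinds are small, and interpolation finishes the proof.
\end{proof}

\subsection{Geodesics with prescribed scattering data}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:velocity} and Proposition~\ref{prop:freeze} show that every geodesic has a scattering datum, with the stated rates. In the coordinates above, write $\nu=(\nu_\alpha,0)_\alpha$, and let $y_\infty$ be the point $(P_\alpha)_\alpha$. Then
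\[
P_t=\iota(t\nu+y(t)),\qquad y(t)\to y_\infty,\qquad \dot y(t)=O(e^{-ct}).
\]
The squared speed is constant. By Lemma~\ref{lem:cluster} and \eqref{eq:split}, it tends to $|\nu|^2_{g_\infty}=\pi\sum N_\alpha|\nu_\alpha|^2$. This proves (i).

Now let $(\nu,y_\infty)$ be an arbitrary scattering datum. Let $\Gamma$ and $\Gamma_\infty$ be the Christoffel symbols of $\iota^*g$ and $g_\infty$. By \eqref{eq:split}, $\Gamma_\infty$ does not depend on the $Z_\alpha$, and $\Gamma_\infty(\nu,\cdot)=0$. Hence, for large $t$ and bounded $y$, the curve $\iota(t\nu+y(t))$ is a geodesic if and only if
\[
\ddot y=\Phi(t,y,\dot y):=-\Gamma_\infty(y)(\dot y,\dot y)-(\Gamma-\Gamma_\infty)(t\nu+y)(\nu+\dot y,\nu+\dot y).
\]
By Lemma~\ref{lem:cluster}, there is $c_0>0$ such that, for bounded $y,\dot y$ and locally uniformly in $\nu$,
\begin{equation}\label{eq:Phi}
\begin{gathered}
|\Phi|\le C(|\dot y|^2+e^{-c_0t}),\qquad|\partial_\nu\Phi|\le Ce^{-c_0t},\\
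|\partial_y\Phi|+|\partial_{\dot y}\Phi|\le C(|\dot y|+e^{-c_0t}).
\end{gathered}
\end{equation}

Fix $0<\delta<c_0$. Let $\mathcal B$ be the set of continuous functions $\omega$ on $[t_0,\infty)$ with $|\omega(t)|\le e^{-\delta t}$, equipped with the distance $\sup_t e^{\delta t}|\omega_1-\omega_2|$. Define
\[
(\mathcal T\omega)(t)=-\int_t^\infty\Phi\Bigl(s,\ y_\infty-\int_s^\infty\omega,\ \omega(s)\Bigr)ds .
\]
By \eqref{eq:Phi}, we have $|\mathcal T\omega|\le C(e^{-2\delta t}+e^{-c_0t})$, and $\mathcal T$ has Lipschitz constant at most $Ce^{-\delta t_0}$. So $\mathcal T$ is a contraction of $\mathcal B$ when $t_0$ is large. Its fixed point $\omega$ gives a geodesic with the prescribed datum, through $y(t)=y_\infty-\int_t^\infty\omega$. This geodesic extends to all $t\in\mathbb R$ by completeness.

Suppose that two geodesics have this datum. By (i), the two functions $\dot y$ decay exponentially. So both lie in $\mathcal B$ if $\delta$ is small and $t_0$ is large. Both are fixed by $\mathcal T$, and hence the geodesics coincide. This proves (ii).

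For fixed $N_1,\dots,N_r$, the scattering data are parametrized by an open subset of $\C^{r}\times\C^N$. By \eqref{eq:Phi}, the fixed point of $\mathcal T$ is a locally Lipschitz function of $(\nu,y_\infty)$, with $t_0$ chosen locally constant. The same is then true of $(P_{t_0},\dot P_{t_0})$, and of the initial condition $(P_0,\dot P_0)$. If $r<N$, these initial conditions form a null set in $T\M_N\cong\C^{2N}$. This proves (iii).
\end{proof}

\section{Positivity of the curvature operator}\label{sect:curvature}

In this section $\Sigma$ is again any of the surfaces in Theorem~\ref{thm:curvature}. Our sign convention is $R_{i\bar jk\bar l}=-\partial_k\partial_{\bar l}g_{i\bar j}$ in normal coordinates.

\subsection{A formula for the curvature}
We first recall the Gauss equation, cf.\ \cite{BS09}:
\begin{equation}\label{eq:gauss}
R(X,\bar X,X,\bar X)=2\int U|\eta|^2-\langle\rho,2a\eta\rangle .
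\end{equation}
Indeed, take normal coordinates with $X=\partial_1$. Since $\partial_{\bar1}D_1=D_1\partial_{\bar1}-U$ on sections of $L$,
\[
-R_{1\bar11\bar1}=\partial_{\bar1}\langle D_1\Psi_1,\Psi_1\rangle=\langle D_1\partial_{\bar1}\Psi_1,\Psi_1\rangle-\int U|\eta|^2+\|D_1\Psi_1\|^2 .
\]
By Lemma~\ref{lem:second}, $\langle\partial_{\bar1}\Psi_1,\Psi_1\rangle$ vanishes identically. So the first term on the right equals $-\|\sd_0U\|^2=-\int U|\eta|^2$. The last term equals $\|\sd_1^*\rho\|^2=\langle\rho,2a\eta\rangle$. This proves \eqref{eq:gauss}.

The horizontal lift turns the difference \eqref{eq:gauss} into a sum.

\begin{proposition}\label{prop:curv}
We have
\[
(1+K)R(X,\bar X,X,\bar X)=2\int m\,Gm+\langle\cQ^{-1}\gamma,\gamma\rangle+2K\int|\eta|^2G|\eta|^2+K\int B|w|^2 .
\]
\end{proposition}

\begin{proof}
We treat the two terms of \eqref{eq:gauss} in turn. By Proposition~\ref{prop:psh}, $\int\Lambda|\eta|^2=\int mU$. Therefore
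\begin{equation}\label{eq:c1}
\int U|\eta|^2=\int m\,Gm+\int B|v|^2(|\eta|^2+m).
\end{equation}
Using \eqref{eq:lin}, \eqref{eq:basic} and \eqref{eq:first}, we compute two divergences:
\begin{align*}
\nabla(B^2\kappa v\bar v^2)&=K|w|^2-|v|^2\zeta\,\overline{vp}-B\kappa\eta\bar\phi\bar v^2+2B^2|v|^2|\kappa|^2,\\
\nb(B\eta\bar\phi v\bar v^2)&=-|\phi|^2|w|^2+(B-|\phi|^2)|v|^2\eta\,\overline{vp}+B\kappa\eta\bar\phi\bar v^2-2|\phi|^2|v|^2\eta\bar\zeta .
\end{align*}
Since $vp=\eta-\zeta$ and $|\phi|^2=1-B$,
\[
-\zeta\,\overline{vp}+(B-|\phi|^2)\eta\,\overline{vp}-2|\phi|^2\eta\bar\zeta=2B|\eta|^2+2|\zeta|^2-|\eta+\zeta|^2 .
\]
So the sum of the two divergences is
\[
2B|v|^2(|\eta|^2+m)-(K+|\phi|^2)|w|^2-|\sigma|^2 .
\]
Its integral vanishes; on the plane this uses Lemma~\ref{lem:growth}. Together with \eqref{eq:c1}, this gives
\begin{equation}\label{eq:c2}
2\int U|\eta|^2=2\int m\,Gm+\int(K+|\phi|^2)|w|^2+\|\sigma\|^2 .
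\end{equation}

Next, by \eqref{eq:P} and \eqref{eq:key1},
\[
\langle\rho,2a\eta\rangle=\|\nb\rho\|^2+(1+K)\|\rho\|^2=\langle\rho,\sigma\rangle-\langle\nb\rho,w\phi\rangle .
\]
Using \eqref{eq:key2} and expanding the squares, we deduce that
\begin{equation}\label{eq:c3}
\begin{split}
\langle\cQ^{-1}\gamma,\gamma\rangle=\langle\epsilon,\cQ\epsilon\rangle&=(1+K)\|w\phi+\nb\rho\|^2+\|(1+K)\rho-\sigma\|^2\\
&=(1+K)\|w\phi\|^2+\|\sigma\|^2-(1+K)\langle\rho,2a\eta\rangle .
\end{split}
\end{equation}
Since $K+|\phi|^2-(1+K)|\phi|^2=KB$, equations \eqref{eq:c2} and \eqref{eq:c3} give
\[
2\int U|\eta|^2-(1+K)\langle\rho,2a\eta\rangle=2\int m\,Gm+\langle\cQ^{-1}\gamma,\gamma\rangle+K\int B|w|^2 .
\]
It remains to add $2K\int U|\eta|^2$ to both sides and apply \eqref{eq:gauss}.
\end{proof}

\subsection{The curvature operator}
The curvature operator of a K\"ahler metric vanishes on $2$-vectors of type $(2,0)+(0,2)$. A real $(1,1)$-vector corresponds to a Hermitian matrix $A=(A^{i\bar j})$. On such a vector, the quadratic form of the curvature operator is a positive multiple of
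\[
R(A,A)=A^{i\bar j}A^{k\bar l}R_{i\bar jk\bar l}.
\]
The matrix $A$ may be indefinite, so the positivity of the terms in Proposition~\ref{prop:curv} does not by itself give the sign of $R(A,A)$.

\begin{proof}[Proof of Theorem~\ref{thm:curvature}]
Consider the three sections
\[
\xi^1=\zeta/\sqrt B,\qquad\xi^2=\sqrt B\,\kappa,\qquad\xi^3=\sqrt{KB}\,v ,
\]
which are linear in $X$. A subscript $i$ indicates the choice $X=\partial_i$. The polarizations of $m$, $\gamma$ and $w$ are
\[
m_{i\bar j}=\sum_{\alpha=1}^3\xi_i^\alpha\overline{\xi_j^\alpha},\qquad
\gamma_{ik}=\xi^1_i\xi^2_k+\xi^2_i\xi^1_k+\phi\,\xi^3_i\xi^3_k,\qquad w_{ik}=Bv_iv_k .
\]
For a Hermitian matrix of functions $\mu_{i\bar j}$, put
\[
W[\mu]_{i\bar jk\bar l}=\int(\mu_{i\bar j}\,G\mu_{k\bar l}+\mu_{k\bar j}\,G\mu_{i\bar l}).
\]
A tensor which is symmetric in $i,k$ and in $j,l$ is determined by its values on $(X,\bar X,X,\bar X)$. Hence Proposition~\ref{prop:curv} gives
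\begin{equation}\label{eq:polar}
(1+K)R_{i\bar jk\bar l}=W[m]_{i\bar jk\bar l}+\langle\cQ^{-1}\gamma_{ik},\gamma_{jl}\rangle+KW[\eta\bar\eta]_{i\bar jk\bar l}+K\int Bw_{ik}\overline{w_{jl}} .
\end{equation}

We contract each term with $A^{i\bar j}A^{k\bar l}$. For $x,y\in\Sigma$, choose unitary frames of $L$ and $T$ at both points, and let $\mathsf A(x,y)$ be the $3\times3$ matrix with entries
\[
\mathsf A^{\alpha\beta}(x,y)=A^{i\bar j}\xi_i^\alpha(x)\overline{\xi_j^\beta(y)} .
\]
Its Hilbert--Schmidt norm $|\mathsf A|$ does not depend on the frames, and $\mathsf A(y,x)=\mathsf A(x,y)^*$. With the real function $m_A=A^{i\bar j}m_{i\bar j}$, the first term of \eqref{eq:polar} contributes
\[
\int m_A\,Gm_A+\iint G(x,y)|\mathsf A(x,y)|^2\ \geq\ \iint G(x,y)|\mathsf A(x,y)|^2 .
\]
The same computation, with $\eta$ in place of the $\xi^\alpha$, shows that the contribution of the third term is nonnegative. The fourth term contributes $K\int B^3(A^{i\bar j}v_i\bar v_j)^2\geq0$.

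For the second term, write $\gamma_{ik}=\sum_{\alpha,\beta}\mathsf M_{\alpha\beta}\xi^\alpha_i\xi^\beta_k$, where
\[
\mathsf M=\begin{pmatrix}0&1&0\\1&0&0\\0&0&\phi\end{pmatrix}
\]
has operator norm $1$. Then
\[
\bigl|A^{i\bar j}A^{k\bar l}\gamma_{ik}(x)\overline{\gamma_{jl}(y)}\bigr|=\bigl|\operatorname{tr}\bigl(\mathsf A^{\mathsf T}\,\mathsf M(x)\,\mathsf A\,\overline{\mathsf M(y)}\bigr)\bigr|\le|\mathsf A(x,y)|^2 .
\]
By \eqref{eq:Qkernel}, the contribution of this term is at most $\iint G_1|\mathsf A|^2$ in absolute value. Altogether,
\[
(1+K)R(A,A)\geq\iint\bigl(G(x,y)-G_1(x,y)\bigr)|\mathsf A(x,y)|^2\geq0 .
\]
So the curvature operator is nonnegative.

By \eqref{eq:GG}, the equality $R(A,A)=0$ forces $\mathsf A\equiv0$. Suppose that we are on the moduli space of the sphere, or on the Riemannian factor $\M_N^0$ in \eqref{eq:split}. By \eqref{eq:kernel}, the map $X\mapsto(\xi^1,\xi^2,\xi^3)$ is then injective on the tangent space. Hence the linear forms $X\mapsto\xi^\alpha(x)$ span its dual, and $\mathsf A\equiv0$ implies $A=0$.

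Finally, the $(1,1)$-part of $(X+\bar X)\wedge(Y+\bar Y)$ is $X\wedge\bar Y-Y\wedge\bar X$. It is nonzero whenever $X$ and $Y$ are linearly independent over $\mathbb R$. So all sectional curvatures are positive in these two cases.
\end{proof}

\end{document}
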